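\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pa}{\partial}
\newcommand{\bv}{\mathbf v}
\newcommand{\br}{\mathbf r}
\newcommand{\bz}{\mathbf z}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\lx}{\lessapprox}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\sX}{\mathsf X}

\title[The Sobolev threshold for 2D ideal MHD]{The sharp Sobolev threshold of the Cauchy problem for the 2D ideal compressible MHD system}
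\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the threshold regularity of the 2D ideal compressible MHD system near a constant magnetized state whose Alfv\'en and sound speeds differ. Let $s_*=1.85767\ldots$ be the real root of $24s^3-52s^2+38s-45=0$. For data with Lipschitz entropy, the Cauchy problem is locally well-posed in $H^s(\R^2)$ if $s>s_*$. If $\frac32<s<s_*$, there are arbitrarily small such data with no $H^s$ solution on any time interval. The exponent is dictated by the cusps of the slow magnetosonic front.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main results}

The ideal compressible MHD system governs an inviscid and perfectly conducting gas. Near a magnetized state it carries fast and slow magnetosonic waves, and the front of the slow waves has cusps. In this paper we show that, in two dimensions, these cusps decide how rough the initial data may be, and we compute the exact threshold. In suitable units the system is
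\begin{equation}\label{MHD}
\left\{\begin{aligned}
&\pa_t\varrho+\nabla\cdot(\varrho u)=0,\\
&\varrho(\pa_t+u\cdot\nabla)u+\nabla P+\tfrac12\nabla|H|^2-H\cdot\nabla H=0,\\
&(\pa_t+u\cdot\nabla)H-H\cdot\nabla u+H\,\nabla\cdot u=0,\qquad \nabla\cdot H=0,\\
&(\pa_t+u\cdot\nabla)S=0.
\end{aligned}\right.
\end{equation}
Here $\varrho$ is the density, $u\in\R^2$ the velocity, $H\in\R^2$ the magnetic field, $S$ the entropy, and $P=e^S\varrho^\gamma$ the pressure, with $\gamma>1$. We use the unknown $U=(u,P,H,S)$ and work in a small ball $\cO$ about the constant state
\[
\bar U=\big(0,1,(\kappa,0),0\big),\qquad 0<\kappa^2\neq\gamma .
\]
The condition on $\kappa$ says that the field does not vanish, and that the Alfv\'en speed differs from the sound speed.

\subsection{Background and history}
The system \eqref{MHD} is symmetrizable, so it is locally well-posed in $H^s(\R^2)$ for $s>2$; see Kato \cite{Kato} and Majda \cite{Majda}. For quasilinear wave equations, Bahouri--Chemin \cite{BC} and Tataru \cite{Tat} went below the classical exponent by means of Strichartz estimates. The theorem of Smith--Tataru \cite{ST} corresponds to $s>\frac74$ for 2D irrotational Euler flow. Zhang \cite{Z1,Z2} reached the same exponent for velocity and density in the presence of sufficiently regular vorticity. For systems with several wave speeds, we mention the work of Schippa--Schnaubelt \cite{SS} on anisotropic Maxwell equations, and that of Zhang \cite{Z3} and Giardi \cite{Gi} on the \emph{incompressible} ideal MHD system.

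Counterexamples to low-regularity well-posedness go back to Lindblad \cite{L1,L2}; for two dimensions see Ohlmann \cite{Ohl}. The work closest to ours is that of An--Chen--Yin \cite{ACY}. Using planar shock formation in the fast family, they proved that both the 2D Euler equations and the system \eqref{MHD}, with $\kappa$ small, are ill-posed in $H^s$ for $s<\frac74$. For the Euler equations this matches \cite{ST,Z1}. For \eqref{MHD} it leaves the range $\frac74<s\le2$ undecided, and we know of no published result in this range, in either direction.

\subsection{Main results}
Let $s_*=1.85767\ldots$ be the unique real root of
\begin{equation}\label{cubic}
24s^3-52s^2+38s-45=0 .
\end{equation}
All initial data below satisfy $\nabla\cdot H_0=0$. A solution with $U-\bar U\in L^\infty_tH^s_x$, $s>1$, is continuous and satisfies \eqref{MHD} almost everywhere.

\begin{thm}\label{main}
Let $\gamma>1$ and $0<\kappa^2\ne\gamma$.
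\begin{itemize}
\item[i)] {\bf (Well-posedness above $s_*$)} There is $\epsilon_0>0$ with the following property. For $s>s_*$ and $M>0$ there is $T>0$ such that every datum with
\begin{equation}\label{dataclass}
\|U_0-\bar U\|_{L^\infty}\le\epsilon_0,\qquad \|U_0-\bar U\|_{H^s}+\|\nabla S_0\|_{L^\infty}\le M
\end{equation}
launches a solution of \eqref{MHD} with
\[
U-\bar U\in C([0,T];H^s),\qquad \nabla U\in L^2([0,T];L^\infty).
\]
The solution is unique in this class. On the set \eqref{dataclass}, the solution map is continuous from $H^s$ to $C([0,T];H^s)$.
\item[ii)] {\bf (Ill-posedness below $s_*$)} Let $\frac32<s<s_*$ and $\eta>0$. There is a datum with $U_0-\bar U$ compactly supported and
\[
\|U_0-\bar U\|_{H^s}+\|\nabla S_0\|_{L^\infty}\le\eta
\]
such that, for every $T>0$, \eqref{MHD} has no solution with $U-\bar U\in L^\infty([0,T];H^s)$.
\end{itemize}
\end{thm}

Part ii) is a consequence of the following norm inflation for smooth data.

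\begin{thm}\label{inflation}
Let $\frac32<s<s_*$. There is $C_1$ such that, for every small $\eta>0$, there is a smooth datum $U_0$ with $U_0-\bar U$ supported in $\{|x|<C_1\eta\}$ and
\[
\|U_0-\bar U\|_{H^s}+\|\nabla S_0\|_{L^\infty}\le\eta,
\]
which has the following property. Every solution on $[0,\eta]$ with values in $\cO$, whose datum agrees with $U_0$ on $\{|x|<C_1\eta\}$, satisfies $\|U-\bar U\|_{L^\infty([0,\eta];H^s)}\ge1/\eta$.
\end{thm}

\begin{remark}
In contrast with the results for the Euler equations, part i) assumes nothing about the vorticity or the current beyond $H^{s-1}$. Both may be unbounded initially. The entropy is only transported, so its Lipschitz bound is necessary for $\nabla U\in L^2_tL^\infty_x$.
\end{remark}

\begin{remark}
The exponent arises as follows. A pulse of frequency $\la$, angular aperture $\delta$ and unit gradient has $H^s$ norm $\la^{s-2}\delta^{-1/2}$, so we take $\delta=\la^{2s-4}$. In a cusp direction the dispersion relation is cubic in the angle, and the pulse diffracts in time $\tau=(\la\delta^3)^{-1}$. If $s>\frac{11}6$, this happens long before it can steepen.

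Now, a perturbation of unit $H^s$ norm, laid along the path of the pulse, can have the local size of a $C^{s-1/2}$ function. Within time $\tau$ it can tilt the pulse by the angle $\tau^{s-1/2}$. This spreads the pulse, reversibly, to the width $R=\delta\tau^{s+1/2}$. In the spread pulse, position determines direction, so a cubic lens of amplitude $\delta^3$ undoes the diffraction. Such a lens is affordable when $\delta^3\le R^{s-1/2}$. The case of equality is \eqref{cubic}, and part i) shows that no other mechanism does better.
\end{remark}

\begin{remark}
We do not decide the endpoint $s=s_*$. Moreover, for $s\ge\frac{11}6$ our lenses are made of entropy. Part i) applies to isentropic flows, but we do not claim that it is sharp within that subclass.
\end{remark}

\begin{remark}
We use several known ideas. The confinement of waves by rough coefficients underlies the counterexamples to Strichartz estimates of Smith--Sogge \cite{SSo} and Smith--Tataru \cite{ST0}. Nonexistence is obtained by superposition, as in \cite{ACY,BL}, together with the relative entropy method of Dafermos and DiPerna; see \cite{Daf}. Our bilinear estimate is an interaction Morawetz inequality in the spirit of Planchon--Vega \cite{PV} and Ifrim--Tataru \cite{IT}. We pass from bilinear to linear bounds by the broad--narrow argument of Bourgain--Guth \cite{BG}.
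\end{remark}

\subsection{Organization of the paper}
Section \ref{pre} describes the wave fronts and decomposes a solution into waves. In Section \ref{data} we construct the lenses and the pulse, and in Section \ref{ill} we prove the ill-posedness.

The remaining sections prove the Strichartz estimate behind part i). Section \ref{bil} treats pairs of waves whose velocities are well separated, and reduces the problem to a thin layer around the cusp directions. Section \ref{apr} measures the coefficients as they are seen by a wave in this layer, and bounds how often rays cross it. Section \ref{lwp} compares the wave, on short time intervals, with an explicit model, and completes the proof. Appendix \ref{app} contains the stability estimate used in Section \ref{ill}.

\section{Preliminaries}\label{pre}

\subsection{The corresponding hyperbolic system}
We write \eqref{MHD} as $\pa_tU+A_1(U)\pa_1U+A_2(U)\pa_2U=0$, and set
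\[
A(U,\xi)=A_1\xi_1+A_2\xi_2,\qquad c^2=\gamma P/\varrho,\qquad b=H/\sqrt\varrho .
\]
For $|\xi|=1$, let the subscripts $n,t$ denote components along $\xi,\xi^\perp$. Freeze $\varrho$ and $c$, and use the unknowns $(u_n,u_t)$, $(P/\varrho c,H_t/\sqrt\varrho)$, $(H_n,S)$. Then
\[
A-u\cdot\xi=\begin{pmatrix}0&\mathsf M^T&0\\ \mathsf M&0&0\\0&0&0\end{pmatrix},\qquad
\mathsf M=\begin{pmatrix}c&0\\ b_t&-b_n\end{pmatrix}.
\]
With $d_\pm=|c\xi\pm b|$, $C_f=\frac12(d_++d_-)$ and $C_s=\frac12(d_+-d_-)$, the eigenvalues are
\[
a_{1,5}=u\cdot\xi\pm C_f,\qquad a_{2,4}=u\cdot\xi\pm C_s,\qquad a_3=u\cdot\xi .
\]
We extend them homogeneously. Note that the slow eigenvalues $a_2,a_4$ are odd in $\xi$.

Since $|b|\ne c$, the matrix $\mathsf M^T\mathsf M$ has distinct eigenvalues. Let $e$ be a unit eigenvector for $C_f^2$ and let $e'=\mathsf Me/C_f$. Then $(e,\pm e',0)$ and $(e^\perp,\pm e'^\perp,0)$ are locally smooth eigenvectors of $A$. Hence there are smooth eigenprojections $\Pi_j(U,\xi)$ with sum $I$, also where $\xi\perp H$. The projection $\Pi_3$ selects $(H_n,S)$ and does not depend on $U$.

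Let $\varphi$ be the angle from $H$ to $\xi$. We define the group velocity $\bv_j=\nabla_\xi a_j$ and, on the unit circle, $K_j=a_j+\pa_\varphi^2a_j$. Then $\pa_\varphi\bv_j=K_j\xi^\perp$. We call the zeros of $K_2=-K_4$ the \emph{cusp directions}.

\begin{lem}\label{geom}
For every state in $\cO$ the following hold.
\begin{itemize}
\item[a)] $K_1$ and $K_5$ do not vanish. The zeros of $K_2$ are simple. They are $\varphi=\pm\varphi_*$ and $\varphi=\frac\pi2$ modulo $\pi$, where $0<\varphi_*<\frac\pi2$.
\item[b)] If $j\in\{2,4\}$, $\xi$ is a cusp direction and $\bv_k(\xi')=\bv_j(\xi)$, then $k=j$ and $\xi'\parallel\xi$.
\item[c)] The slow families are genuinely nonlinear in the direction $\varphi_*$.
\end{itemize}
\end{lem}

\begin{proof}
a) Put $\Sigma=c^2+|b|^2$ and $\Delta=|c^2-|b|^2|$. From $d_\pm^2=\Sigma\pm2c|b|\cos\varphi$ we get $d_\pm+d_\pm''=\frac34d_\pm+\frac14\Delta^2d_\pm^{-3}$. Thus $K_1=-K_5>0$, and
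\[
K_2=\frac{C_s}4\Big(3-\frac{\Delta^2(2\Sigma+d_+d_-)}{(d_+d_-)^3}\Big).
\]
On $(0,\frac\pi2)$ the product $d_+d_-$ has positive derivative and runs from $\Delta$ to $\Sigma$. So the bracket has positive derivative and runs from $2-2\Sigma/\Delta<0$ to $3-3\Delta^2/\Sigma^2>0$. The factor $C_s=cb_n/C_f$ has a simple zero at $\frac\pi2$.

b) Let $\bv=\bv_j(\xi)$. The product $\prod_{k\ne3}(\bv\cdot\xi'-a_k(\xi'))$ is a binary quartic form in $\xi'$. It is nonzero, by a) and analyticity. Its $k$-th factor vanishes to second order wherever $\bv_k=\bv$, and its $j$-th factor vanishes to third order at $\pm\xi$. A further coincidence with $k\ne3$ would therefore give five roots. If $\bv=\bv_3=u$, the quartic is $c^2(b\cdot\xi')^2|\xi'|^2$, which has no triple root.

c) Since $b_nb_t\ne0$, a slow simple wave can be parametrized by $\varrho$. Along it $u_n'=C_s/\varrho$ and $(H_t^2/2)'=C_s^2-c^2$, so that $a_2'=(\varrho C_s)'/\varrho$. The quantity $z=\varrho^2C_s^2$ satisfies $(z-\varrho^2c^2)(z-\varrho H_n^2)=z\varrho H_t^2$. Differentiating, we find
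\[
\varrho^{-1}z'\,(C_s^2-C_f^2)=(\gamma+1)c^2(C_s^2-b_n^2)+3C_s^2(C_s^2-c^2).
\]
The right side is negative, because $C_s^2<\min(b_n^2,c^2)$.
\end{proof}

\subsection{Decomposition of waves}
Let $U$ be a smooth solution on $[0,T]$, $T\le1$, with values in $\cO$. We put $L(t)=1+\|\nabla U(t)\|_{L^\infty}$.

A Fourier multiplier is \emph{adapted} to a parallelogram if it is supported there and has bounded derivatives after rescaling to the unit square. Its kernel then has bounded integral and decays rapidly off the dual parallelogram. We use the same term for a sector of aperture $\omega$ in $\{|\xi|\sim\mu\}$. For such a multiplier $n$ and smooth $F$,
\begin{equation}\label{comm}
\|[F(U),n(D)]\|_{L^q\to L^q}\lesssim L/(\mu\omega),\qquad 1\le q\le\infty .
\end{equation}
On $\{|\xi|\sim\mu\}$, a smooth homogeneous symbol $a(U,\xi)$ is a rapidly convergent sum of products $F(U)n(\xi)$. We define $a(U,D)$ with the coefficients on the left. Then \eqref{comm} gives the usual first-order calculus for products and adjoints.

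Fix a partition of unity of the circle into narrow arcs, such that only one of its functions is nonzero near each cusp direction of $\bar U$. We take $\cO$ so small that this remains true for all states in $\cO$. Let $\chi_\mu$ be the product of one of these functions with a Littlewood--Paley cutoff at frequency $\mu$, and let $\tilde\Delta_\mu$ be a wider Littlewood--Paley projection. The \emph{components} of $U$ are
\[
V=\chi_\mu(D)\,\Pi_j(U,D)\,\tilde\Delta_\mu U .
\]
Together with the lowest frequency block, they sum to $U-\bar U$. Since $\nabla\cdot H=0$, the components with $j=3$ contain only the entropy. By \eqref{comm} and the standard bound for $[\tilde\Delta_\mu,A_k(U)]\pa_kU$ (see \cite[Lemma 2.100]{BCD}), for $s>1$ we have
\begin{gather}
\|V\|_{L^2}+L^{-1}\|(\pa_t+ia_j(U,D))V\|_{L^2}\lesssim\mu^{-s}\|U-\bar U\|_{H^s},\label{V2}\\
\|V\|_{L^\infty}\lesssim \frac L\mu,\qquad\|(\pa_t+ia_j(U,D))V\|_{L^\infty}+\|(A-a_j)(U,D)V\|_{L^\infty}\lesssim \frac{L^2}\mu .\label{Vinf}
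\end{gather}

\begin{definition}
A \emph{wave} of family $j$ and frequency $\mu$ is a function $f$ with spectrum in the support of one $\chi_\mu$, such that $\|f(t)\|_{L^2}\le1$ and $\|(\pa_t+ia_j(U,D))f(t)\|_{L^2}\le L(t)$.
\end{definition}

\subsection{Moving frames}\label{frames}
Fix a slow family $a=a_j$ and a cusp direction of $\bar U$. Choose linear coordinates in which this direction is $(1,0)$. On a narrow double cone around it,
\[
a(U,\xi)=\xi_1h(U,p),\qquad p=\xi_2/\xi_1,\qquad \bv=(h-ph_p,\,h_p).
\]
By Lemma \ref{geom}, $h_{ppp}\neq0$ there, and $h_{pp}$ vanishes exactly on a smooth graph $p=p_*(U)$.

To a point $\bz=(x,p)$ we attach the coordinates $(\zeta,y)$ given by $x'=x+(\zeta-py,\,y)$. Thus $\pa_\zeta=\pa_1$ and $\pa_y=\pa_2-p\pa_1$. The dual variables are $(k,l)$, and $Q$ is the multiplier with symbol $q=l/k$. Suppose that $\bz$ moves according to
\begin{equation}\label{ray}
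\dot x=\bv(U(t,x),p),\qquad \dot p=-G
\end{equation}
for some function $G$. At fixed $x'$ we then have $\dot y=-h_p$ and $\dot\zeta=-h-Gy$. So in the moving frame the operator $\pa_t+ia(U,D)$ becomes
\begin{equation}\label{frame}
\mathcal P=\pa_t+\big(h_0(t,Q)+W_0\big)\pa_\zeta+W_1\pa_y .
\end{equation}
Here, with $h_1(U,q)=(h(U,p+q)-h(U,p))/q$,
\begin{gather*}
h_0(t,q)=h(U(x),p+q)-h(U(x),p)-h_p(U(x),p)\,q,\\
W_0=h(U(x'),p)-h(U(x),p)-Gy,\qquad W_1=h_1(U(x'),Q)-h_1(U(x),Q).
\end{gather*}

\section{Constructions of initial data}\label{data}

In this section and the next, $\frac32<s<s_*$ and $\eta$ are fixed.

\subsection{The profile}
We use the family $a=a_2$ and the direction $\varphi_*$. Since $a\ne0$ there, we can choose the coordinates of Section \ref{frames} so that also $\bv(\bar U,0)=(1,0)$. Then
\[
\bar h(p):=h(\bar U,p)=1+\mathfrak bp^3+O(p^4),\qquad\mathfrak b\neq0 .
\]
Let $\br(U,\xi)$ be a real eigenvector, even and homogeneous of degree zero in $\xi$. At $(\bar U,(1,0))$ put $\br_1=\br$, $\br_2=\frac12\br\cdot\nabla_U\br$ and $\Gamma=\br\cdot\nabla_Ua$. By Lemma \ref{geom}, $\Gamma\neq0$. Differentiating $A_1\br=a\br$ gives
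\begin{equation}\label{r2}
(\br_1\cdot\nabla_UA_1)\br_1+2(A_1-1)\br_2=\Gamma\br_1 .
\end{equation}

Let $B(t,X,Y)$ solve the Burgers equation $\pa_tB+\Gamma B\pa_XB=0$. We take $B(0)\in C_c^\infty$ with $\Gamma\pa_XB(0)\ge-1/\eta$, and with equality on an open set. Then $B$ is smooth for $t<\eta$, its $L^2$ norm is constant, and $\|\pa_XB(t)\|_{L^2}\to\infty$ as $t\to\eta$. Hence $\||D_X|^sB(t)\|_{L^2}\to\infty$. We can therefore choose first $\eta_1>0$, and then $t_1<\eta$ and $\Psi\in C_c^\infty$, so that
\begin{equation}\label{choice}
\eta_1\||D_X|^sB(0)\|_{L^2}\ll\eta,\qquad
\eta_1|\langle B(t_1),\pa_X^2\Psi\rangle|\gg\eta^{-1}\||D_X|^{2-s}\Psi\|_{L^2}>0.
\end{equation}

Let $\eta_2>0$ be a further small constant, to be fixed in Section \ref{ill}. Put $B^\circ=\chi(D)B$, where $0\le\chi\le1$ is smooth, even and compactly supported in $\{k\neq0\}$. We choose $\chi$ so that
\[
\|B^\circ-B\|_{C^1([0,t_1];H^3)}\le\eta_2 .
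\]
Finally, let $\la\to\infty$ and set $\delta=\eta_1^{-2}\la^{2s-4}$. Constants may depend on everything except $\la$, unless we write $C(B)$; such a constant is independent of $\eta_2$.

\subsection{The background}
For every function $S(x)$, the state $U^b=(0,1,(\kappa,0),S(x))$ is an exact stationary solution. On it $h(U^b,p)=\mathfrak n(x)\bar h(p)$, where $\mathfrak n=e^{S/2\gamma}$. So we may prescribe the function $\mathfrak n$ freely.

If $s<\frac{11}6$, we take $\mathfrak n=1$, $p(t)=0$ and $x(t)=(t,0)$. Suppose now that $\frac{11}6\le s<s_*$. Put $\alpha=s_*-\frac12$. Equation \eqref{cubic} is equivalent to
\[
d:=3+6\alpha-6\alpha^2=4+2\alpha-9/\alpha=0.0863\ldots
\]
With a small $\iota>0$, we define
\[
\beta=\la^{-\iota},\qquad\Lambda=\la^d,\qquad\tau=\frac{\beta}{\la\delta^3},\qquad\vt=\frac{\Lambda\delta}\beta,\qquad R=\delta\tau\vt=\frac\Lambda{\la\delta}.
\]
Then $\tau\to0$, and
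\begin{equation}\label{sizes}
\la\delta^3\le\tau^{-1}\le\la^{0.15},\qquad\delta\le\la^{-0.28},\qquad\delta\le\vt\le\la^{-0.19}.
\end{equation}
We restrict $\la$ to a sequence along which $t_1/\tau$ is an integer.

Choose a smooth, even, $1$-periodic function $\Theta\not\equiv0$, supported within $\eta_2$ of the half-integers, with $\int_0^1\Theta^3=0$. Put
\[
\mathcal V=-\mathfrak b\,\Theta\Big/\int_0^1\Theta^4,\qquad\Phi(\sigma)=\int_0^\sigma(\mathfrak b+\mathcal V\Theta^3).
\]
Then $\Phi$ is periodic and odd, so
\begin{equation}\label{means}
\int_0^1\mathcal V\Theta^2=\int_0^1\mathcal V\Theta^2\Phi=0 .
\end{equation}
These periodic functions will always be evaluated at $t/\tau$.

For $0\le t\le t_1$, define $p(t)$ and $x(t)$ by
\[
\bar h''(p(t))=\vt\,\Theta'(t/\tau),\qquad\dot x=\bv(\bar U,p),\qquad x(0)=0 .
\]
Then $p=O(\vt)$ and $\dot x=(1,0)+O(\vt^2)$. Given $x'$, let $t'$ be the time at which $x_1(t')=x_1'$, and let $y'=x_2'-x_2(t')$. We set
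\begin{equation}\label{index}
\mathfrak n(x')=1-\frac{\dot p(t')}{\bar h(p(t'))}\,y'\,\chi_0\Big(\frac{y'}\tau\Big)+\delta^3\,\mathcal V\Big(\frac{t'}\tau\Big)\Big(\frac{y'}R\Big)^3\chi_0\Big(\frac{y'}R\Big),
\end{equation}
and $\mathfrak n(x')=1$ if there is no such $t'$. Here $\chi_0\in C_c^\infty$ equals $1$ on a large interval. The first perturbation in \eqref{index} tilts the pulse, and the second is the cubic lens.

\begin{lem}\label{small}
If $\iota$ is small, then $\|\mathfrak n-1\|_{H^s}+\|\nabla\mathfrak n\|_{L^\infty}\to0$.
\end{lem}

\begin{proof}
The first perturbation has support of area $O(\tau)$, and its derivatives of order $i$ are $O(\vt\tau^{-i})$. For the second, the corresponding sizes are $O(R)$ and $O(\delta^3R^{-i})$. Put $\sigma=s-\frac12\in[\frac43,\alpha)$. Interpolating between $L^2$ and $H^2$, we bound the $H^s$ norms by
\[
\vt\tau^{-\sigma}\sim\la^{d-(3+6\sigma-6\sigma^2)+O(\iota)},\qquad
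\delta^3R^{-\sigma}\sim\la^{\sigma(4+2\sigma-9/\sigma-d)} .
\]
On $[\frac43,\alpha]$ the function $3+6\sigma-6\sigma^2$ decreases to $d$, and $4+2\sigma-9/\sigma$ increases to $d$. So both exponents are negative. Since $\sigma>1$, the same quantities bound the gradients.
\end{proof}

\subsection{The pulse}
In the frame of $(x(t),p(t))$ we put $X=\la\zeta$, $Y=\la\delta y$ and
\[
w=\la^{-1}\mathsf w(t,X,Y),\qquad\text{so that}\quad\|w\|_{L^2}=\eta_1\la^{-s}\|\mathsf w\|_{L^2}.
\]
We call $\eta_1^{-1}\la^s\|\cdot\|_{L^2}$ the \emph{normalized norm}.

If $s<\frac{11}6$, we take $\mathsf w=B^\circ$ and $\mathcal U=I$. Otherwise, with $\mathsf Q=D_Y/D_X$, we define
\[
\mathcal U=\exp\big(-\tfrac12\Lambda\Theta\,\mathsf Q^2\pa_X-\beta\Phi\,\mathsf Q^3\pa_X\big),\qquad
\mathcal K(\sigma)=3\beta\int_0^\sigma\mathcal V\Theta^2\,(\mathsf QY\mathsf Q+3\beta\Phi\mathsf Q^4)\,\pa_X .
\]
The operator $\mathcal U$ is unitary, and $\mathcal K$ is periodic by \eqref{means}. We take
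\[
\mathsf w=\mathcal U\,(I-\Lambda^{-1}\mathcal K)B^\circ .
\]
This function is real, and its spectrum lies in a fixed compact subset of $\{k\ne0\}$. By nonstationary phase, it is $O(\Lambda^{-\infty})$ and rapidly decreasing outside $\{|X|+|Y|\le C\Lambda\}$.

\begin{lem}\label{pulse}
Uniformly on $[0,t_1]$, and in the normalized norm,
\[
(\pa_t+ia(U^b,D))w=\la^{-1}\,\mathcal U\pa_tB^\circ+o(1).
\]
\end{lem}

\begin{proof}
We use \eqref{frame} with $G=-\dot p$. If $s<\frac{11}6$, the only error is $h_0\pa_\zeta=O(\la\delta^3)=o(1)$.

Let $s\ge\frac{11}6$. Since $\mathfrak n=1$ on the curve, \eqref{ray} holds. It suffices to work where $|y|\le CR$ and $|\zeta|\le C\delta R$. There $t'-t=O(\vt R)$, $y'-y=O(\vt^3R)$, and both cutoffs in \eqref{index} equal $1$. Hence, for $q=O(\delta)$,
\begin{align*}
h_0&=\tfrac12\vt\Theta'q^2+\mathfrak bq^3+O(\vt\delta^3),\\
W_0&=\delta^3\mathcal V\,(y/R)^3+O(\vt\delta^3+\vt^5\delta+\vt^4\delta^2),\qquad W_1=O(\vt^4\delta).
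\end{align*}
By \eqref{sizes}, the error terms and $W_1\pa_y$ contribute $o(1)$. What remains of $\mathcal P$ is
\[
\pa_t+\tau^{-1}\big(\tfrac12\Lambda\Theta'\mathsf Q^2+\beta\mathfrak b\,\mathsf Q^3+\beta\mathcal V\,(Y/\Lambda)^3\big)\pa_X .
\]
We have $\mathcal U^{-1}Y\mathcal U=Y+\Lambda\Theta\mathsf Q+3\beta\Phi\mathsf Q^2$. After conjugation by $\mathcal U$ the $\mathsf Q^2$ terms cancel, and so do the leading $\mathsf Q^3$ terms, by the definition of $\Phi$. The conjugated operator is
\[
\pa_t+(\tau\Lambda)^{-1}\mathcal K'+O(\tau^{-1}\Lambda^{-2}),
\]
where the last term acts on Schwartz functions with spectrum in our compact set. Applied to $(I-\Lambda^{-1}\mathcal K)B^\circ$, it gives $\pa_tB^\circ+O(\Lambda^{-1}+\tau^{-1}\Lambda^{-2})$. Finally, $\tau^{-1}\Lambda^{-2}\le\la^{-0.02}$.
\end{proof}

We now define the datum, starting from $U^b+\br(\bar U,D)w(0)$. The magnetic part of $\br(\bar U,\xi)$ is orthogonal to $\xi$, so the magnetic perturbation has a Schwartz stream function. We cut off this stream function, and the other components of the pulse, at distance $\eta$ from the origin. This changes the pulse by $O(\la^{-\infty})$. The result is our smooth datum $U_0$, and $U_0-\bar U$ is supported in $\{|x|\lesssim\eta\}$. The $H^s$ norm of the pulse is at most $C\eta_1\||D_X|^sB(0)\|_{L^2}+o(1)$. By \eqref{choice} and Lemma \ref{small}, $U_0$ satisfies the bound of Theorem \ref{inflation} for large $\la$.

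\section{The ill-posedness and norm inflation}\label{ill}

\begin{proof}[Proof of Theorem \ref{inflation}]
We use the approximate solution
\[
\tilde U=U^b+\br(U^b,D)w+\br_2w^2,\qquad\mathcal E=\pa_t\tilde U+A_k(\tilde U)\pa_k\tilde U .
\]
In the normalized norm, $\tilde U(0)-U_0=o(1)$. The symbol of $\mathcal U$ has modulus one, so estimating Fourier transforms in $L^1$ gives
\[
\|\tilde U-\bar U\|_{L^\infty}\to0,\qquad\limsup\|\nabla\tilde U\|_{L^\infty}\le C(B).
\]
By \eqref{comm} and Lemmas \ref{small} and \ref{pulse}, the part of $\mathcal E$ that is linear in $w$ equals $\la^{-1}\br_1\,\mathcal U\pa_tB^\circ+o(1)$. The remaining terms have normalized norm at most $C(B)+o(1)$. Thus $\mathcal E$ has normalized norm at most $C(B)+o(1)$ at all times.

Suppose now that $t/\tau$ is at distance at least $2\eta_2$ from the half-integers. Then $p=0$, $\dot x=(1,0)$, $U^b=\bar U$ where the pulse is concentrated, and $\mathsf w-B^\circ\to0$ in the Schwartz class. (If $s<\frac{11}6$, this holds at all times.) By \eqref{r2}, the quadratic terms of $\mathcal E$ equal $\Gamma\br_1w\pa_1w+o(1)$, and the cubic terms are $o(1)$. Therefore
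\[
\mathcal E=\la^{-1}\br_1(\pa_tB^\circ+\Gamma B^\circ\pa_XB^\circ)+o(1),
\]
which has normalized norm at most $C(B)\eta_2+o(1)$. The excluded times have measure $O(\eta_2)$. So the normalized $L^1_tL^2_x$ norm of $\mathcal E$ is at most $C(B)\eta_2+o(1)$.

Let $U$ be a solution as in the theorem. We may assume that $U-\bar U\in L^\infty_tH^s_x$. Take $C_1$ large. By Lemma \ref{stab}, on a fixed neighbourhood of $x(t_1)$ the normalized norm of $(U-\tilde U)(t_1)$ is at most $C(B)\eta_2+o(1)$.

We test $U(t_1)-\bar U$ against $(\pa_X^2\Psi)(\la\zeta,\la\delta y)$. The $H^{-s}$ norm of this function is at most $C\la^{-s-1}\delta^{-1/2}\||D_X|^{2-s}\Psi\|_{L^2}$. Since $t_1/\tau$ is an integer, we obtain
\[
\||D_X|^{2-s}\Psi\|_{L^2}\,\|U(t_1)-\bar U\|_{H^s}\gtrsim\eta_1\Big(|\langle B(t_1),\pa_X^2\Psi\rangle|-C(B)\eta_2\|\pa_X^2\Psi\|_{L^2}-o(1)\Big).
\]
We fix $\eta_2$ small, then take $\la$ large, and conclude by \eqref{choice}.
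\end{proof}

\begin{proof}[Proof of Theorem \ref{main} ii)]
Apply Theorem \ref{inflation} with $2^{-n}\eta$ in place of $\eta$, for all large $n$. Translate the resulting perturbations so that their balls are disjoint and lie in a bounded set, and add them. The sum converges in $H^s$, and its entropy converges in $C^1$. A solution in $\bar U+L^\infty([0,T];H^s)$ is continuous with values in $L^\infty$, so it stays in $\cO$ for a short time. Theorem \ref{inflation} then shows that its norm is at least $2^n/\eta$ for all large $n$. This is a contradiction.
\end{proof}

\section{Interaction of waves with different velocities}\label{bil}

We turn to well-posedness. From now on, $U$ is a smooth solution on $[0,T]$, $T\le1$, with values in $\cO$ and
\begin{equation}\label{boot}
\|U-\bar U\|_{L^\infty H^{s_*}}\le M,\qquad\|\nabla U\|_{L^2L^\infty}\le1 .
\end{equation}
In particular, $U(t)$ is bounded in $C^{s_*-1}$. Constants may depend on $M$.

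\begin{thm}\label{str}
Under \eqref{boot}, every wave $f$ of family $j\ne3$ and frequency $\la$ satisfies $\|f\|_{L^2L^\infty}\le C_\epsilon\la^{s_*-1+\epsilon}$ for all $\epsilon>0$.
\end{thm}

We may assume that $\la$ is large. With $\alpha=s_*-\frac12=1.357674\ldots$, we redefine the parameters as follows; the exponents are rounded.
\begin{gather*}
\delta=\la^{2\alpha-3}=\la^{-0.28465},\qquad\tau=(\la\delta^3)^{-1}=\la^{-0.14605},\\
\vt_0=\tau^\alpha=\la^{-0.19828},\qquad R=\delta\tau\vt_0=\la^{-0.62898},\qquad R^{\alpha-1}=\la^{-0.22497},\\
\tau_1=\vt_0^{2\alpha-2}=\la^{-0.14184},\qquad\vt_1=\tau_1^\alpha=\la^{-0.19258},\qquad\delta_1=\frac R{\tau_1\vt_1}=\la^{-0.29456}.
\end{gather*}
Equation \eqref{cubic} says precisely that
\begin{equation}\label{crit}
\la R^\alpha=1/\tau .
\end{equation}
Our goal is the bound $\|f\|_{L^2L^\infty}^2\lx\la^2\delta$.

Here $X\lx Y$ means $X\le C_\epsilon\la^{C\epsilon}Y$, with $\epsilon$ arbitrarily small and $C$ absolute. We truncate kernels at $\la^\epsilon$ times their natural scale. The resulting errors are $O(\la^{-\infty})$ after all integrations, and we omit them. Sets described by $\lesssim$, $\sim$ or $\lx$ will be enlarged a bounded number of times; each estimate is proved for all values of the implicit constants.

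\subsection{A bilinear estimate}
For each $\phi$, fix a smooth partition of unity $\{\chi_I\}$ of the circle into arcs $I$ of length $2\phi$, and write $f_I=\chi_I(D)f$. We evaluate $\bv_j(U,I)$ and $K_j(U,I)$ at the centre of $I$.

\begin{lem}\label{flux}
There is $c_0>0$ such that the following holds. Let $f,g$ be waves of families $j,j'$ and of frequencies at least $\mu$. Let $\ell\ge1/(\mu\phi)$ and $w>0$. Consider pairs of arcs with $\|\bv_j(\cdot,I)-\bv_{j'}(\cdot,I')\|_{C^1(\cO)}\lesssim\phi$. Let $\Omega_{II'}$ be the set of $(t,x,x')$ such that $x$ and $x'$ lie within $\ell$ of a point where $U(t)$ satisfies
\begin{equation}\label{sep}
w\le|\bv_j(U,I)-\bv_{j'}(U,I')|\le2w,\qquad\phi\big(\phi+|K_j(U,I)|+|K_{j'}(U,I')|\big)\le c_0w .
\end{equation}
Then
\[
\sum_{I,I'}\int_{\Omega_{II'}}|f_I(t,x)|^2|g_{I'}(t,x')|^2\,dx\,dx'\,dt\lesssim\frac\ell{w\phi}.
\]
\end{lem}

\begin{proof}
We may assume that $\phi^2\lesssim w\lesssim\phi$ and $\ell\ll w\phi$, as otherwise there is nothing to prove. Let $\mu'$ be the frequency of $f$.

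\emph{Step 1.} We claim that $F_I=(\pa_t+ia_j(U,D))f_I$ satisfies $\sum_I\|F_I\|_{L^2}^2\lesssim L^2/\phi^2$. For any choice of signs, the multiplier $n=\sum\pm\chi_I$, cut off to $|\xi|\sim\mu'$, is smooth at the scale $\mu'\phi$. Divide the plane into squares of side $1/(\mu'\phi)$. The block of $n(D)$ between two squares that are $i$ sides apart has $L^2$ norm $O(\langle i\rangle^{-10})$. On these squares $U$ varies by $O(L\langle i\rangle/\mu'\phi)$. So \eqref{comm} holds for $n$, with $q=2$ and $\omega=\phi$. Averaging over the signs proves the claim.

\emph{Step 2.} Write $a_j(U,\xi)-a_j(U,\xi')=(\xi-\xi')\cdot\int_0^1\bv_j(U,\xi'+\sigma(\xi-\xi'))\,d\sigma$. For $\xi,\xi'$ in the sector $I$, the integral differs from $\bv_j(U,I)$ by an adapted symbol of size $\phi(\phi+|K_j(U,I)|)$. This gives the density--flux identity
\begin{gather*}
\pa_t|f_I|^2+\nabla\cdot\big(\bv_j(U,I)|f_I|^2+\mathbf j_I\big)=\mathbf s_I,\qquad\sum_I\|\mathbf s_I\|_{L^1}\lesssim L/\phi,\\
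|\mathbf j_I|\le C\phi\big(\phi+|K_j(U,I)|\big)\,\mathcal K_I*|f_I|^2 .
\end{gather*}
Here $\mathbf s_I$ consists of $2\operatorname{Re}F_I\bar f_I$ and the terms in which the divergence falls on $U$. The kernel $\mathcal K_I\ge0$ satisfies $\int\langle x/\ell\rangle^{10}\mathcal K_I\le C$. The same identity holds for $g_{I'}$.

\emph{Step 3.} Split the set of states satisfying \eqref{sep} into finitely many parts, on each of which the relative velocity has nearly a fixed direction $\mathbf e$. Fix one part and a small $c>0$. Let $\Psi_1$ be a cutoff to its $c\phi$-neighbourhood, and let $\Psi_2$ be a cutoff to the ball of radius $cw\phi$. Put $\Psi=\Psi_1(U(x))\Psi_2(x-x')$.

On the support of $\Psi$ we have $|U(x)-U(x')|\lesssim(cw\phi)^{s_*-1}\ll w$, because $w\gtrsim\phi^2$. Hence the vector $\bv_j(U(x),I)-\bv_{j'}(U(x'),I')$ has length $O(w)$ there, and its $\mathbf e$-component is at least $w/2$. We differentiate in time the bounded quantity
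\[
\sum_{I,I'}\iint\arctan\Big(\frac{\mathbf e\cdot(x-x')}\ell\Big)\,\Psi\,|f_I(x)|^2|g_{I'}(x')|^2\,dx\,dx' .
\]
The sources and the derivatives of $\Psi$ contribute $O(L/\phi)$. The derivative of the arctangent, paired with the two velocities, contributes at least
\[
\frac w{2\ell}\sum_{I,I'}\iint\Big\langle\frac{\mathbf e\cdot(x-x')}\ell\Big\rangle^{-2}\Psi\,|f_I(x)|^2|g_{I'}(x')|^2\,dx\,dx' .
\]
When it is paired with $\mathbf j_I$ or $\mathbf j_{I'}$, we move the convolution onto the weight. This gives at most $Cc_0$ times the last expression, plus $O(w\|\nabla\Psi\|_{L^\infty})=O(L/\phi)$. We fix $c_0$ small and integrate in time.
\end{proof}

\subsection{Reduction to a layer}
Let $f$ be a slow wave whose cone contains a cusp direction. Let $\delta\le\phi\lesssim(\delta\tau)^{1/2}$. Let $\mathcal B(t)$ be the supremum of $|f_If_{I'}|(t,x)$ over arcs $I,I'$ with $\operatorname{dist}(I,I')\sim\phi$, and over points $x$ for which the distance from $I$ to the cusp direction of $U(t,x)$ is
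\[
\text{(I)}\quad\lesssim\vt_0,\qquad\text{or}\qquad\text{(II)}\quad\sim\vt,\ \text{ where }\vt_0\le\vt\lesssim\delta\tau/\phi .
\]

\begin{lem}\label{red}
Theorem \ref{str} follows if, in both cases,
\begin{equation}\label{goal}
\int_0^T\mathcal B(t)\,dt\lx\la^2\delta .
\end{equation}
\end{lem}

\begin{proof}
Let $f$ be any wave with $j\ne3$. Fix a large $C_0$ and then a large $N=N(\epsilon)$. Put $\mathcal S_\phi=\max_I\|f_I\|_{L^\infty}$. Let $\mathcal T_\phi$ be the supremum of $\min_i|f_{I_i}(x)|$ over all $x$ and all triples of arcs whose mutual distances lie between $C_0\phi$ and $CN\phi$. A piece at scale $N\phi$ is an adapted multiplier applied to a sum of $O(N)$ pieces at scale $\phi$. At each point, all but $O(C_0)$ of these are bounded by $\mathcal T_\phi$. So $\mathcal S_{N\phi}\le CC_0\mathcal S_\phi+CN\mathcal T_\phi$, with $C$ independent of $N$. Iterating down to the scale $\delta$, and using Bernstein's inequality there, we get
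\[
\|f\|_{L^\infty}\lx\la\delta^{1/2}+\sum_{\phi\ge\delta}\mathcal T_\phi .
\]

In a triple, two of the centres lie on the same side of the cusp direction of $U(t,x)$. Let $\vt$ be the larger of their distances to it. If the cone has no cusp direction, or if the wave is fast, take any two arcs and $\vt=1$. By Lemma \ref{geom}, their relative speed is $w\sim\vt\operatorname{dist}(I,I')$, and \eqref{sep} holds if $C_0$ is large.

Take $\ell=\la^\epsilon/(\la\phi)$. Then $|f_I(x)|^2\lesssim\la^2\phi\,\|f_I\|_{L^2(B(x,\ell))}^2$. By Lemma \ref{flux}, the pairs with a given dyadic $w$ contribute to $\int\mathcal T_\phi^4\,dt$ at most
\[
C(\la^2\phi)^2\frac\ell{w\phi}\lx\frac{\la^3}w .
\]
If $w\ge\delta\tau$, this is at most $\la^4\delta^2$, as required. The remaining pairs have $\phi^2\lesssim\phi\vt\lesssim\delta\tau$, so they fall under (I) or (II).
\end{proof}

\section{A priori estimates near a cusp}\label{apr}

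We use the notation of Section \ref{frames}, with $\xi_1\sim\la$ on the spectrum of $f$. Throughout, the parameters satisfy
\[
\la^{-0.3}\le\phi\le\vt\le1,\qquad R\le r\le\la^{-0.47}.
\]
In particular, $r^{s_*-1}\le\la^{-0.1}\phi$ and $\la\phi r\ge\la^{0.07}$.

\subsection{Rays, layers and cells}
Let $U^\flat$ be the part of $U$ with frequencies at most $\la$. For $\bz=(x,p)$ we write $U^\flat(\zeta,y)$ in the frame of $\bz$, and $h_U=\nabla_Uh(U(x),p)$. We define
\[
G=h_U\cdot\frac{U^\flat(0,R)-U^\flat(0,-R)}{2R},\qquad
W(y)=h_U\cdot\big(U^\flat(0,y)-U^\flat(0,0)\big)-Gy .
\]
A \emph{ray} is a solution of \eqref{ray} with this $G$; we cut off the vector field outside the narrow cone. Its divergence in $(x,p)$ is $O(L)$, so the flow preserves $d\bz=dx\,dp$ up to a bounded factor. A dot denotes the derivative along rays. We put
\[
\theta=p-p_*(U^\flat(t,x)),\qquad\cL_\vt=\{(t,\bz):|\theta|\lesssim\vt\}.
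\]
Then $|\dot\theta|\lesssim L$. In $\cL_\vt$ we have $|\pa_q^2h_0|\lesssim\vt+|q|$.

The \emph{cell} of $\bz$ is $\cQ_\bz=\{|\zeta|\lx\phi r,\ |y|\lx r\}$. On it, by Taylor's formula,
\begin{equation}\label{W0W}
|W_0-W|\lx L\phi r,\qquad\text{and the symbol $W_1$ has size $\lx Lr$.}
\end{equation}
Let $\sX_{\phi,p}=\chi\big((D_2-pD_1)/\la\phi\big)$, where $\chi\in C_c^\infty$ equals $1$ on a large interval. Let $\psi\in C_c^\infty((-3,3)^2)$ equal $1$ on $[-2,2]^2$. We define the localized wave and the \emph{$(\phi,r)$-mass} by
\[
f_\bz=\frac1{\phi r}\,\psi\Big(\frac\zeta{\phi r},\frac yr\Big)\sX_{\phi,p}f,\qquad m(t,\bz)=\|f_\bz\|_{L^2}^2 .
\]
Then $\int m\,d\bz\lesssim1$. Up to negligible errors, $f_\bz$ has spectrum in $\{k\sim\la,\ |q|\lesssim\phi\}$.

Different resolutions are compared by local orthogonality. Let $\la^{-0.3}\le\phi'\le\vt$. Let $\mathcal D$ be a ball of radius $r$, or a box $\{|\zeta|\lesssim\vt r,\ |y|\lesssim r\}$ of slope $p_0$. Let $n$ be supported in $\{|l|\lesssim\la\vt\}$, with $|n^{(i)}|\lesssim r^i$, and let $\varsigma$ be a measure on $\{|p-p_0|\lesssim\vt\}$. Then
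\begin{multline}\label{LO}
\int\|n(D_2-pD_1)f\|_{L^2(\mathcal D)}^2\,d\varsigma(p)\\
\lesssim\sup_{\xi_1\sim\la}\int|n(\xi_2-p\xi_1)|^2\,d\varsigma(p)\ \int_{|p'-p_0|\lesssim\vt}\|\sX_{\phi',p'}f\|_{L^2(\la^\epsilon\mathcal D)}^2\,\frac{dp'}{\phi'} .
\end{multline}
Indeed, $f$ is a constant multiple of $\int\la^{-1}D_1\sX_{\phi',p'}(\sX_{\phi',p'}f)\,dp'/\phi'$. Only the slopes $|p'-p_0|\lesssim\vt$ contribute. By the decay of the kernels, the inner function may be restricted to $\la^\epsilon\mathcal D$. Then \eqref{LO} follows from Plancherel's theorem and the Cauchy--Schwarz inequality.

For a function $g(t,\bz)\ge0$, let $g^*(t,x)$ be the supremum of $g(t,x',p)$ over the points of $\cL_\vt$ with $|x'-x|\lx r$. We define
\[
\E_{\vt,r}[g]=\frac1\vt\int_{\cL_\vt}g^*(t,x)\,|\sX_{\vt,p}f(t,x)|^2\,dx\,dp\,dt .
\]
Thus $\E_{\vt,r}[L^2]\lesssim1$ and $\E_{\vt,r}[g]\lesssim\E_{\vt,r}[g^2]^{1/2}$. We cover the plane by balls of radius $r$, on which $p_*(U^\flat)$ varies by much less than $\vt$, and apply \eqref{LO}. This shows that the $(\phi,r)$-mass satisfies
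\begin{equation}\label{gm}
\int_{\cL_\vt}g\,m\,d\bz\,dt\lx\E_{\vt,r}[g].
\end{equation}

\subsection{The coefficients as seen by the wave}
Let $V_\mu$ be the sum of the two components of $U$ at frequency $\mu$ that belong to the family of $f$ and to the cones around $\pm(1,0)$. Given $\vt$ and $p$, we split $U^\flat-\bar U$ into $O(\log^2\la)$ \emph{pieces}. Each piece has a frequency $\mu\le\la$ and an angle $\omega$, and we put $\nu=\mu\omega$. There are three kinds.
\begin{itemize}
\item \emph{Transversal pieces}: the lowest block, and the components not contained in any $V_\mu$. For these, $\omega=1$.
\item \emph{Outer pieces}: $\chi_\omega(Q)V_\mu$, where $\chi_\omega$ is a dyadic cutoff to $|q|\sim\omega$, and $\omega>\la^\epsilon\vt$.
\item \emph{Core pieces}: the remaining part of $V_\mu$, where $|q|\lesssim\omega:=\la^\epsilon\vt$.
\end{itemize}
Let $\cA^r$ be the supremum of a piece over $\{|x'-x|\lx r+1/\nu\}$. By \eqref{Vinf} and Bernstein's inequality,
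\begin{equation}\label{triv}
\cA^r\lesssim\mu^{-1}\min\big(L,(\omega/\delta)^{1/2}\big).
\end{equation}
We also set
\[
\cF=\sup_{\cQ_\bz}|h_U\cdot\pa_yU^\flat-G|,\qquad\cW_r=\sup_{|y|\lx r}|W(y)| .
\]
The function $W$ is linear in $U^\flat$. We denote by $\cW^{\rm tr}$ and $\cW^{\rm core}$ the suprema, over $|y|\le3R$, of the contributions to $W$ of the transversal and of the core pieces.

\begin{lem}\label{coef}
If $\vt\le\la^{-2\epsilon}$, then every transversal or outer piece satisfies
\begin{equation}\label{EA}
\E_{\vt,r}[(\cA^r)^2]^{1/2}\lx\mu^{-\alpha}\omega^{-3/2}\langle\nu r\rangle^{1/2},
\end{equation}
and $\E_{\vt,R}[\cW^{\rm tr}]\lx R^\alpha$. For all $\vt$,
\begin{equation}\label{EF}
\E_{\vt,r}[\cF^2]^{1/2}\lx\vt+(r/\delta)^{1/2},\qquad\E_{\vt,R}[\cW_r]\lx r\vt+r^\alpha\vt^{\alpha-3/2}.
\end{equation}
\end{lem}

\begin{proof}
For the lowest block, \eqref{EA} is trivial. Otherwise we apply Lemma \ref{flux} to $f$ and $\mu^{s_*}V$, where $V$ is the component in question. We use arcs of length $c\omega$, with $c$ small, and $r+1/\nu\le\ell\lx r+1/\nu$. The relevant arcs of $f$ meet the layer.

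For a transversal piece, the relative speed is $w\sim1$ by Lemma \ref{geom} b), if $\cO$ is small. For an outer piece, the relevant arcs of $V$ lie at distance $\sim\omega$ from the cusp direction, so $w\sim\omega^2$. In both cases \eqref{sep} holds. On a ball of radius $r$, the square of $(\cA^r)^*$ is bounded by $\mu^2\omega$ times the mass of these arcs of $V$ in a concentric ball of radius $\ell$. Therefore
\[
\E_{\vt,r}[(\cA^r)^2]\lx\mu^{2-2s_*}\omega\cdot\frac{r+1/\nu}{\omega^3},
\]
which is \eqref{EA}.

If $\vt>\la^{-2\epsilon}$, then \eqref{EF} follows from $\cF\lesssim L$ and $\cW_r\lx Lr$. Otherwise, note that on a piece $\pa_y$ costs $\nu$ and $\pa_\zeta$ costs $\mu$, and that $\phi\le\omega$. Also, $G$ is an average of $h_U\cdot\pa_yU^\flat$. So a piece contributes to $\cF$ and to $\cW_r$, respectively, $\lx$
\begin{equation}\label{contr}
\nu\min(1,\nu r)\cA^r\qquad\text{and}\qquad\min(1,\nu r)^2\cA^r+\mathbf 1_{\nu r>1}\,r\min(\nu,1/R)\cA^R .
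\end{equation}
For a core piece, \eqref{triv} bounds these by $L\omega$ and $Lr\omega$. For the other pieces, \eqref{EA} bounds them in the mean by $\mu^{3/2-\alpha}r^{1/2}\le(r/\delta)^{1/2}$ and by $r^\alpha\omega^{\alpha-3/2}$. Summing over the pieces proves the remaining claims.
\end{proof}

We will also need the evolution of a piece along a ray. Let $n(U(x),p,\xi)$ be adapted to $\{|k|\sim\mu,\ |q|\lesssim\omega\}$, together with $\omega\nabla_{U,p}n$. On the line $\zeta=0$, both $W_0$ and $W_1$ are $O(L|y|)$. So \eqref{comm}, \eqref{Vinf} and \eqref{frame} give
\begin{equation}\label{along}
\frac d{dt}(nV_\mu)(0,y)=-\big(h_0\pa_\zeta\,nV_\mu\big)(0,y)+O\big(L^2(\nu^{-1}+|y|)\big).
\end{equation}

\subsection{Transport of cells}
Let $e(t,\bz)=\|\mathcal Pf_\bz\|_{L^2}$, where $\bz$ moves along its ray. The energy estimate gives
\begin{equation}\label{mdot}
|\dot m|\lesssim Lm+e\,m^{1/2}.
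\end{equation}

\begin{lem}\label{cell}
We have
\[
\|e\|_{L^2(\cL_\vt)}\lx\frac{\phi\vt}r+\frac{\vt+(r/\delta)^{1/2}}\phi .
\]
\end{lem}

\begin{proof}
In the moving frame, $\psi$ and $\sX=\chi(D_y/\la\phi)$ do not depend on time. Thus
\[
\phi r\,\mathcal Pf_\bz=\psi\,\sX\mathcal Pf+\psi\,[\mathcal P,\sX]f+[\mathcal P,\psi]\,\sX f .
\]
Let $W_0^\flat$ be $W_0$ with $U$ replaced by $U^\flat$ in the arguments of $h$. Then $W_0-W_0^\flat=O(L/\la)$, and on the cell
\[
|\pa_yW_0^\flat|+r^{-1}|W_0|\lx\cF+L\phi .
\]

\emph{The commutator with $\psi$.} On the spectrum of $\sX f$, the symbol of $h_0\pa_\zeta$ has size $\la\phi^2\vt$. On the scale of its kernel, $\psi$ varies by $1/(\la\phi r)$. Using also \eqref{W0W}, we get
\[
\|[\mathcal P,\psi]\sX f\|_{L^2}\lx\Big(\frac{\phi\vt}r+\frac\cF\phi+L\Big)\|\sX f\|_{L^2(\cQ_\bz)} .
\]
This is acceptable by \eqref{gm} and \eqref{EF}.

\emph{The commutator with $\sX$.} The term $h_0\pa_\zeta$ commutes with $\sX$. The operator $\sX$ is a convolution in $y$ at the scale $1/(\la\phi)$. Put $\mathsf N=(1+\pa_y/\la\phi)^{-1}$, write $v=(1+\pa_y/\la\phi)\mathsf Nv$, and integrate by parts once in the kernel. For any functions $F$ and $v$, this gives
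\begin{equation}\label{line}
\|\psi\,[F,\sX]v\|_{L^2}\lesssim(\la\phi)^{-1}\|\pa_yF\|_{L^\infty(\cQ_\bz)}\|\mathsf Nv\|_{L^2(\cQ_\bz)} .
\end{equation}
Take $F=W_0^\flat$ and $v=\pa_\zeta f$. Split the symbol of $\mathsf N$ into its part on $|l|\lesssim\la\vt$, which we label by $\vt'=\vt$, and dyadic parts on $|l|\sim\la\vt'$, $\vt'>\vt$. Let $d\varsigma=dp/\phi$ on an interval of length $O(\vt)$. For each part, the supremum in \eqref{LO} is $O((\vt/\vt')^2)$. By \eqref{LO} and \eqref{EF}, the contribution to $\|e\|_{L^2(\cL_\vt)}$ is
\[
\lx\frac1\phi\sum_{\vt'}\frac\vt{\vt'}\,\E_{\vt',r}\big[(\cF+L\phi)^2\big]^{1/2}\lx\frac{\vt+(r/\delta)^{1/2}}\phi .
\]

\emph{The remaining terms.} These are $\psi\sX\mathcal Pf$, the commutator with $(W_0-W_0^\flat)\pa_\zeta$, and the commutator with $W_1\pa_y$. For the last one we expand $W_1$ into products and use \eqref{line}, noting that $\mathsf N\pa_y=\la\phi(1-\mathsf N)$. Together these terms are bounded by $\|\mathcal Pf\|_{L^2(\cQ_\bz)}+L\|f\|_{L^2(\cQ_\bz)}$. At a fixed time, a given point belongs to $\cQ_\bz$ for a set of $\bz$ in the layer of measure $\lx\vt\phi r^2$. So their contribution is $\lx(\vt/\phi)^{1/2}\le\vt/\phi$.
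\end{proof}

\subsection{Crossings of the layer}
The next lemma shows that, on average, a ray crosses the layer of width $\sigma^\alpha$ at most $1/\sigma$ times.

\begin{lem}\label{cross}
Let $\sigma\in\{\tau,\tau_1\}$, and let $m$ be the $(\phi,R)$-mass, with $\phi\le\sigma^\alpha$. Then
\[
\int_{\cL_{\sigma^\alpha}}|\dot\theta|\,m\,d\bz\,dt\lx\sigma^{\alpha-1}.
\]
\end{lem}

\begin{proof}
Let $r=\sigma^{\alpha+2}$, and let $\tilde m$ and $\cF$ refer to the $(\sigma^\alpha,r)$-cells. We have $(r/\delta)^{1/2}\le\la^{-0.09}\le\sigma^{\alpha-1}$. So Lemma \ref{cell} and \eqref{mdot} give
\begin{equation}\label{coarse}
\int_{\cL_\sigma}|\dot{\tilde m}|\,d\bz\,dt\lx1/\sigma .
\end{equation}

\emph{Step 1: $\dot\theta$ is slowly varying, up to a small error.} By the equation for $U$,
\[
\dot\theta=\mathfrak DU^\flat+O(\cF+L^2/\la),\qquad
\mathfrak D=-h_U\cdot\pa_y-\nabla_Up_*(U^\flat)\cdot(\bv\cdot\nabla-A_k\pa_k).
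\]
We work in $\cL_\sigma$ and split $U^\flat$ into pieces with the parameter $\vt=\sigma^{1/2}$. Every piece $V$ satisfies
\begin{equation}\label{null}
|\mathfrak DV|\lesssim\nu\cA^r+L^2/\nu,\qquad\Big|\frac d{dt}\mathfrak DV\Big|\lesssim\mu\omega^2\cdot\nu\cA^r+L^2/\omega .
\end{equation}
For transversal pieces this follows from \eqref{Vinf}. For the other pieces, we use the last bound in \eqref{Vinf} and \eqref{comm} to replace $A_k\pa_k$ by $ia(U,D)$, at the cost $L^2/\nu$. Since $\bv\cdot\xi-a=-kh_0$, what remains of $\mathfrak D$ is a multiplier of size $\nu$. This gives the first bound. The second follows from \eqref{along}, from $|h_0|\lesssim\omega^2$, and from the first bound applied to $h_0\pa_\zeta V$.

Let $\Xi$ be the sum of $\mathfrak DV$ over the pieces with $\mu\omega^2\le1/\sigma$. Since $\omega\ge\sigma^{1/2}$, \eqref{null} gives
\[
|\dot\theta-\Xi|+\sigma|\dot\Xi|\lx g:=\cF+\sigma^{1/2}L^2+\sum_{\rm pieces}\min(1,\sigma\mu\omega^2)\,\nu\cA^r .
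\]
For core pieces, $\nu\cA^r\lx\sigma^{1/2}L$. For the others, \eqref{EA} and $\alpha>\frac54$ give
\[
\E_{\sigma^{1/2},r}[\nu\cA^r]\lx\mu^{1-\alpha}\omega^{-1/2}+(r/\delta)^{1/2}\le(\mu\omega^2)^{1-\alpha}+\sigma^{\alpha-1}.
\]
Therefore
\begin{equation}\label{Eg}
\E_{\sigma^{1/2},r}[g]\lx\sigma^{\alpha-1}.
\end{equation}

\emph{Step 2: an almost monotone quantity.} With a cutoff $\chi_0$ equal to $1$ near $0$, put
\[
\mathcal M=\frac\Xi{(\Xi^2+\sigma^{2\alpha-2})^{1/2}}\,\arctan\Big(\frac\theta{\sigma^\alpha}\Big)\chi_0\Big(\frac\theta\sigma\Big).
\]
This function is bounded and supported in $\cL_\sigma$. There, by Step 1,
\[
\sigma^\alpha\dot{\mathcal M}\ge c\,|\Xi|\,\mathbf 1_{\cL_{\sigma^\alpha}}-C\la^{C\epsilon}\big(g+\sigma^{\alpha-1}L\big).
\]
We multiply by $\tilde m$, integrate by parts along each ray, and integrate over the rays. By \eqref{gm}, \eqref{coarse} and \eqref{Eg},
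\[
\int_{\cL_{\sigma^\alpha}}|\Xi|\,\tilde m\,d\bz\,dt\lx\sigma^{\alpha-1}.
\]
The pieces in $\Xi$ have $\mu\le\sigma^{-2}$. So $|\nabla_x\Xi|\lx L^2\sigma^{-2}$ and $|\pa_p\Xi|\lx L\sigma^{-1/2}$. Hence $\Xi$ changes by $\lx L^2\sigma^{\alpha-1}$ when $x$ changes by $\lx r$ and $p$ by $O(\sigma^\alpha)$. Now $\tilde m$ is an average of $\sigma^{-\alpha}|\sX_{\sigma^\alpha,p}f|^2$ over a cell. It follows that $\E_{\sigma^\alpha,R}[|\Xi|]\lx\sigma^{\alpha-1}$. The lemma follows from $|\dot\theta|\lx|\Xi|+g$, \eqref{gm} and \eqref{Eg}.
\end{proof}

\subsection{Stopping times}\label{stop}
Let $\cL$ be $\{|\theta|\lesssim\vt\}$ or $\{|\theta|\sim\vt\}$, and let $T_*\le1$. Suppose that a function $g\ge1/T_*+L+|\dot\theta|/\vt$ and a mass $m$ satisfy
\begin{equation}\label{hyp}
\int_{\cL_\vt}g\,m\,d\bz\,dt+\|e\|_{L^2(\cL_\vt)}\lx1/T_* .
\end{equation}
On each ray, we cover the times spent in $\cL$ by non-overlapping intervals $J$. Each $J$ starts in $\cL$ and ends when $\int_Jg$ reaches a small fixed constant, or at the time $T$. Then $|J|\le T_*$, and on $J$ the ray stays in a slightly enlarged $\cL$. Put
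\[
\cN_J=\sup_Jm+\Big(\int_Je\Big)^2 .
\]
By \eqref{mdot}, $\cN_J\lesssim\inf_Jm+T_*\int_Je^2$. Moreover, $\inf_Jm\lesssim\int_Jgm$, unless $J$ ends at $T$, in which case $\inf_Jm\le m(T)$. Hence
\begin{equation}\label{sumJ}
\int_{\rm rays}\sum_J\cN_J\lx1/T_* .
\end{equation}

\section{The Strichartz estimate and well-posedness}\label{lwp}

\subsection{The model equation}
Let $h_0(t,q)$ be taken along a ray, on a time interval $J$. For a function $v$ with source $E$ we write $\|v\|_J=\|v\|_{L^\infty(J;L^2)}+\|E\|_{L^1(J;L^2)}$.

\begin{lem}\label{model}
\textup{a)} Let $v$ have spectrum in $\{|k|\sim\mu,\ |q|\sim\omega\}$ and solve $(\pa_t+h_0\pa_\zeta)v=E$. Then, for every fixed $(\zeta,y)$,
\[
\|v(\cdot,\zeta,y)\|_{L^2(J)}\lesssim\mu^{1/2}\omega^{-1}\|v\|_J .
\]
\textup{b)} Let $v$ have spectrum in $\{k\sim\la,\ |q|\lesssim\phi\}$ and solve $(\pa_t+(h_0+\pa_tZ)\pa_\zeta)v=E$, where $Z(t,y)$ is real. Assume that $|\pa_yZ|\lesssim1/(\la R)$ and $|\theta|\lesssim\vt$ on $J$, and that $\phi\vt|J|\lesssim R$. Let $\mathcal G[v](t)$ be the supremum of $\|n_1(D)v\;n_2(D)v\|_{L^\infty}$ over multipliers adapted to sectors of aperture $\sim\phi$ at distance $\sim\phi$ from each other. Then
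\[
\int_J\mathcal G[v]\,dt\lesssim\Big(\la^{3/2}\phi^{-1/2}|J|^{1/2}+\frac{\la|J|}R\Big)\|v\|_J^2 .
\]
If $|\theta|\sim\vt\gg\phi$ on $J$, the factor $\phi^{-1/2}$ may be replaced by $\vt^{-1/2}$.
\end{lem}

\begin{proof}
First let $Z=0$. By Duhamel's formula we may assume $E=0$. Let $\mathcal H(q)=\int_{t'}^th_0(\cdot,q)$. Then $|\mathcal H'''|\sim|t-t'|$, and the higher derivatives are $O(|t-t'|)$. The key is the trapezoid formula
\begin{equation}\label{trap}
\mathcal H(q)-\mathcal H(q')-\frac{q-q'}2\big(\mathcal H'(q)+\mathcal H'(q')\big)=-\frac12\int_{q'}^q(q-z)(z-q')\mathcal H'''(z)\,dz ,
\end{equation}
whose right side does not involve the quadratic part of $\mathcal H$.

In a), the $TT^*$ kernel is an oscillatory integral with phase $k\mathcal H(q)$. The vector field $\pa_k+\frac q2\pa_l$ applied to this phase gives \eqref{trap} with $q'=0$, which has size $\omega^3|t-t'|$. Applied to adapted symbols, it gains $1/\mu$. Two integrations by parts bound the kernel by $\mu^2\omega\langle\mu\omega^3(t-t')\rangle^{-2}$. Schur's test gives a).

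In b), we choose at each time a point $x(t)$ and multipliers that nearly realize the supremum. We then apply $TT^*$ on $L^2(\R^4)$. The phase is
\[
(x(t)-x(t'))\cdot(k+k',\,l+l')-k\mathcal H(q)-k'\mathcal H(q'),
\]
and the amplitude is supported where $|q-q'|\sim\phi$. The vector field $\pa_k-\pa_{k'}+\frac{q+q'}2(\pa_l-\pa_{l'})$ annihilates the first term. On the other two it gives, up to sign, the expression \eqref{trap}. So the kernel is $O\big((\la^2\phi)^2\langle\la\phi^3(t-t')\rangle^{-2}\big)$, and $\|\mathcal G[v]\|_{L^2(J)}\lesssim\la^{3/2}\phi^{-1/2}\|v\|_J^2$.

If $|\theta|\sim\vt\gg\phi$, then $|\mathcal H''|\sim\vt|t-t'|$. We use the field $\pa_l-\pa_{l'}$ instead, which replaces $\la\phi^3$ by $\la\phi^2\vt$.

For general $Z$, put $\tilde v=e^{Z\pa_\zeta}v=v(t,\zeta+Z,y)$. For fixed $k\sim\la$, the function $e^{ikZ}$ has Lipschitz constant $O(1/R)$ in $y$. So its commutator with an adapted multiplier has norm $O(1/\la\phi R)$. We truncate $h_0$ to $|q|\lesssim\phi$, where $kh_0$ has size $\la\phi^2\vt$. Then $\tilde v$ solves the equation with $Z=0$, with an additional source $O(\phi\vt/R)\|v\|_{L^2}$. So $\|\tilde v\|_J\lesssim\|v\|_J$.

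Finally, consider $e^{Z\pa_\zeta}n_i(D)v-n_i(D)\tilde v$. Its $L^2$ norm is $O(1/\la\phi R)\|v\|_{L^2}$, and that of its $y$-derivative is $O(1/R)\|v\|_{L^2}$. Its spectrum lies in $k\sim\la$, so its supremum is $O(\phi^{-1/2}/R)\|v\|_{L^2}$. By Bernstein's inequality for the other factor, $\mathcal G[v]\le\mathcal G[\tilde v]+C\la R^{-1}\|v\|_{L^2}^2$.
\end{proof}

\subsection{The core pieces}
The core pieces travel almost exactly with $f$, and Lemma \ref{flux} says nothing about them. We estimate them with Lemma \ref{model} a), on the slightly longer time scale $\tau_1$.

\begin{lem}\label{core}
Let the pieces be formed with $\vt=\vt_0$. Let $m$ be the $(\phi,R)$-mass, with $\delta\le\phi\le\vt_0$. Then
\[
\la\int_{\cL_{\vt_0}}\cW^{\rm core}\,m\,d\bz\,dt\lx\frac\phi{\delta\tau}.
\]
\end{lem}

\begin{proof}
We have $\la\cW^{\rm core}\lx L\la R\vt_0\le L\la^{0.173}$. This suffices if $\phi\ge\la^{-1/4}$, so let $\phi\le\la^{-1/4}$.

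\emph{Step 1: the critical pieces.} We split the core pieces further into dyadic angles $\omega$, down to $\omega\sim R^{\alpha-1}$. By \eqref{triv} and \eqref{contr}, each new piece contributes $\lx LR\omega\min(\nu R,1/\nu R)$. This is $\lx LR^\alpha$, except for the \emph{critical} pieces, which have $|q|\sim\omega$ and
\begin{equation}\label{critical}
R^{\alpha-1}\max\Big(\nu R,\frac1{\nu R}\Big)\le\omega\lx\vt_0 .
\end{equation}
For these, $\nu R\le\la^{0.03}$. Let $\tilde\chi_\omega$ be a wider cutoff to $\{|k|\sim\mu,\ |q|\sim\omega\}$. Then
\[
\cW^{\rm core}\lx LR^\alpha+\cR,\qquad\cR=\sum_{\rm critical}\min(1,\nu R)^2\sup_{|\zeta|\lx1/\mu,\ |y|\lx R+1/\nu}|\tilde\chi_\omega V_\mu| .
\]
By \eqref{crit}, it remains to show that $\int_{\cL_{\vt_0}}\cR\,m\lx R^\alpha$.

\emph{Step 2: a finer mass.} Let $m_1$ be the $(\delta_1,R)$-mass. We apply \eqref{LO} with $\vt=\phi$, $\phi'=\delta_1$ and a point mass $\varsigma$. It bounds $m(\bz)$, up to $\la^{C\epsilon}$, by the average of $m_1(\bz')$ over $x'\in\cQ_\bz$ and $|p'-p|\lesssim\phi$. By \eqref{critical}, $\phi\ll\omega$ and $\mu\phi R\le\phi R^{1-\alpha}\le1$. Hence, for such $\bz'$, the quantity $\cR(\bz)$ is bounded by $\cR(\bz')$, formed with enlarged boxes and cutoffs. It therefore suffices to prove
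\begin{equation}\label{Rm1}
\int_{\cL_{\vt_1}}\cR\,m_1\,d\bz\,dt\lx R^\alpha .
\end{equation}

\emph{Step 3: stopping times.} To a critical piece we associate $r=\omega\vt_1\tau_1$. By \eqref{critical},
\[
\la^{0.06}(R+1/\nu)\le r\le\la^{-0.5326},\qquad\mu r=\nu R/\delta_1 .
\]
So \eqref{EF} gives
\[
\E_{\vt_1,R}[\mu\cW_r+L\nu r]\lx\mu r\,\la^{-0.163}\le\frac{\la^{-0.01}\nu R}{\tau_1}\le\frac{\langle\nu R\rangle^{2/3}}{\tau_1}.
\]
We apply Section \ref{stop} to $m_1$, with $\vt=\vt_1$, $T_*=\tau_1$ and
\[
g=\frac{2L}{\tau_1}+\frac{|\dot\theta|}{\vt_1}+\sum_{\rm critical}\langle\nu R\rangle^{-2/3}(\mu\cW_r+L\nu r).
\]
The bound for $gm_1$ in \eqref{hyp} follows from the last estimate and Lemma \ref{cross} with $\sigma=\tau_1$. Lemma \ref{cell} gives $\|e\|_{L^2(\cL_{\vt_1})}\lx\tau_1^{-1}+\la^{0.123}$. Thus \eqref{sumJ} holds.

\emph{Step 4: a critical piece on one interval $J$.} In the frame of the ray, put
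\[
v=\psi\Big(\frac\zeta{\omega r},\frac yr\Big)\tilde\chi_\omega V_\mu .
\]
The cutoff equals $1$ on the box in the definition of $\cR$. It does not disturb the spectrum, because $\nu r\ge\la^{0.06}$. We have
\[
(\pa_t+h_0\pa_\zeta)v=\psi\,\tilde\chi_\omega\big(\mathcal P-W_0\pa_\zeta-W_1\pa_y\big)V_\mu+[h_0\pa_\zeta,\psi]\,\tilde\chi_\omega V_\mu .
\]
We use \eqref{V2}, and \eqref{W0W} with $\omega$ in place of $\phi$. In the term with $W_1$, we move $\pa_y$ onto $\tilde\chi_\omega$. The $L^2$ norm of the right side is then
\[
\lx\mu^{-s_*}\big(L+\mu\cW_r+L\nu r+\omega\vt_1/r\big)\lesssim\mu^{-s_*}\langle\nu R\rangle^{2/3}g .
\]
So $\|v\|_J\lx\mu^{-s_*}\langle\nu R\rangle^{2/3}$. The box consists of $\lx\langle\nu R\rangle$ rectangles of size $\mu^{-1}\times\nu^{-1}$, and on each of them $|v|^2$ is bounded by a local average. By Lemma \ref{model} a), the supremum over the box has $L^2(J)$ norm
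\[
\lx\mu^{1/2-s_*}\omega^{-1}\langle\nu R\rangle^{7/6}=\nu^{-\alpha}\omega^{\alpha-1}\langle\nu R\rangle^{7/6}.
\]
Since $\frac76<\alpha<2$ and $\omega^{\alpha-1}\lx\tau_1^{1/2}$, we get $\|\cR\|_{L^2(J)}\lx R^\alpha\tau_1^{1/2}$. Hence $\int_J\cR\,m_1\lx R^\alpha\tau_1\cN_J$. Now \eqref{sumJ} gives \eqref{Rm1}.
\end{proof}

\subsection{Proof of Theorem \ref{str}}
We prove \eqref{goal}, using the $(\phi,R)$-cells. Let $\cL=\cL_{\vt_0}$ in case (I), and $\cL=\{|\theta|\sim\vt\}$ in case (II).

Take $x,I,I'$ as in the definition of $\mathcal B(t)$. Suppose that the slope of $\bz$ is within $\phi$ of $I$, and that $x$ lies in the box $\{|\zeta|\le\phi R,\ |y|\le R\}$ of $\bz$. Then $f_I(x)=\phi R\,\chi_I(D)f_\bz(x)$, and likewise for $I'$. These $\bz$ lie in $\cL$ and form a set of measure $\sim\phi^2R^2$. Consequently
\[
\int_0^T\mathcal B\,dt\lesssim\int_\cL\mathcal G[f_\bz]\,d\bz\,dt .
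\]
By \eqref{sumJ}, it suffices to choose $T_*$ and $g$ so that \eqref{hyp} holds and, on every stopping interval,
\begin{equation}\label{last}
\int_J\mathcal G[f_\bz]\,dt\lx T_*\la^2\delta\,\cN_J .
\end{equation}
Note that $\la/R\le\la^2\delta$. Also, by \eqref{W0W},
\begin{equation}\label{feq}
\|(\pa_t+(h_0+W)\pa_\zeta)f_\bz\|_{L^2}\lx e+L\la\phi R\,m^{1/2}.
\end{equation}

\emph{Case} (II). Take $T_*=\delta\tau/\vt$ and $g=CL/T_*+\la\cW_R$. We have $T_*\ll\vt$, so $g$ dominates $|\dot\theta|/\vt$. Since $\phi\ll\vt_0$, we have $\phi\vt T_*\le R$, and Lemma \ref{cell} gives the bound for $e$ in \eqref{hyp}. By \eqref{crit} and \eqref{EF},
\[
\la\,\E_{\vt,R}[\cW_R]\lx\la R\vt+\tau^{-1}\vt^{\alpha-3/2}\lesssim1/T_* ,
\]
because $\la R\delta\tau\le1$ and $\delta\le\vt_0^{5/2-\alpha}$. So \eqref{hyp} holds. By \eqref{feq}, Lemma \ref{model} b) applies with $Z=0$ and $\|f_\bz\|_J^2\lx\cN_J$. Since $\la^{3/2}\vt^{-1/2}T_*^{1/2}=T_*\la^2\delta$, we obtain \eqref{last}.

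\emph{Case} (I). Take $T_*=\delta\tau/\phi\le\tau$, form the pieces with $\vt=\vt_0$, and put
\[
g=\frac{2L^2}{T_*}+\frac{|\dot\theta|}{\vt_0}+\la\cW^{\rm tr}+\la\cW^{\rm core}.
\]
Then $\phi\vt_0T_*=R$ and $\la\phi R\le1/T_*$. The condition \eqref{hyp} follows from \eqref{crit} and Lemmas \ref{coef}, \ref{cell}, \ref{cross} and \ref{core}.

It remains to remove the contribution $W^{\rm out}$ of the outer pieces to $W$. These pieces oscillate along the ray. On $J$ we put $Z(t,y)=\int_{\inf J}^tW^{\rm out}(t',y)\,dt'$ for $|y|\le3R$, and we extend $Z$ continuously by constants in $y$. We claim that
\begin{equation}\label{Z}
|\pa_yZ|\le1/(\la R).
\end{equation}

Let $V$ be an outer piece. Since $\omega\gg|\theta|$, we have $|h_0|\sim\omega^3$ on its spectrum. Let $i\in\{1,2\}$. We apply \eqref{along} to the multiplier $h_U\,\pa_y^i(h_0\pa_\zeta)^{-1}\chi_\omega$, which has size $\nu^i/(\mu\omega^3)$. We bound the boundary terms by \eqref{triv}, and we use $\int_JL^2\le\tau$. For every interval $J'\subset J$ and $|y|\le3R$, this gives
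\[
\Big|\int_{J'}h_U\cdot\pa_y^iV(0,y)\,dt\Big|\lesssim\frac{\nu^i}{\mu\omega^3}\Big(\frac1\mu\Big(\frac\omega\delta\Big)^{1/2}+\Big(\frac1\nu+R\Big)\tau\Big).
\]
The contribution of $V$ to $\pa_yW$ is $h_U\cdot\pa_yV(0,y)$ minus its average over $|y|\le R$. We use $i=1$ if $\nu R\ge1$. If $\nu R\le1$, we use $i=2$ and the mean value theorem. In both cases the contribution to $\pa_yZ$ is $O\big(R(\omega\delta)^{-1/2}+R\tau\omega^{-2}\big)$. Since $\omega\ge\vt_0$,
\[
\la R\,|\pa_yZ|\lx\la R^2(\vt_0\delta)^{-1/2}+\la R^2\tau\vt_0^{-2}\le\la^{-0.016}+\la^{-0.007}.
\]
This proves \eqref{Z}.

By \eqref{feq} and the choice of $g$, Lemma \ref{model} b) now applies with $\|f_\bz\|_J^2\lx\cN_J$. Since $\la^{3/2}\phi^{-1/2}T_*^{1/2}=T_*\la^2\delta$, we again obtain \eqref{last}. By Lemma \ref{red}, this proves Theorem \ref{str}. \qed

\subsection{Proof of Theorem \ref{main} i)}
We use three classical facts about symmetrizable systems, for solutions with values in a compact subset of $\cO$; see \cite{Majda} and \cite[Chapter 4]{BCD}.
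\begin{itemize}
\item Data in $\bar U+H^\infty$ launch smooth solutions, which persist as long as $\nabla U\in L^1_tL^\infty_x$.
\item For $\sigma\ge0$, $\|U(t)-\bar U\|_{H^\sigma}\le C\exp\big(C\int_0^tL\big)\|U_0-\bar U\|_{H^\sigma}$.
\item Two solutions whose gradients are bounded in $L^1_tL^\infty_x$ satisfy $\|U-U'\|_{L^\infty L^2}\le C\|U_0-U_0'\|_{L^2}$.
\end{itemize}

Let $U_0$ be smooth and satisfy \eqref{dataclass}. Suppose that on $[0,T]$ the solution takes values in $\cO$, and that $\|\nabla U\|_{L^2L^\infty}\le1$. Then $\|U-\bar U\|_{L^\infty H^s}\lesssim M$. The transport equation gives $\|\nabla S\|_{L^\infty}\lesssim M$. Apart from its lowest block, $(u,P,H)$ is a sum of components with $j\ne3$. By \eqref{V2}, Bernstein's inequality and Theorem \ref{str}, with $\epsilon<s-s_*$,
\[
\|\nabla U\|_{L^2L^\infty}\le C(M)\Big(T^{1/2}+\sum_{\la\ \rm dyadic}\la^{1-s}\min\big(T^{1/2}\la,\ \la^{s_*-1+\epsilon}\big)\Big).
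\]
The right side tends to zero with $T$. Moreover, $\|U(t)-U_0\|_{L^\infty}\lesssim T^{1/2}$. By continuity, the solution exists and obeys these bounds up to a time $T(M,s)>0$.

For general data we use the Bona--Smith argument \cite{BS}. Let $U^{(\mu)}$ be the solution whose datum is $U_0$ truncated smoothly at the dyadic frequency $\mu$. The truncation preserves $\nabla\cdot H=0$, and it preserves \eqref{dataclass} up to a constant factor. So these solutions exist on a common interval, and
\[
\mu^s\|U^{(2\mu)}-U^{(\mu)}\|_{L^\infty L^2}+\mu^{-1}\|U^{(\mu)}-\bar U\|_{L^\infty H^{s+1}}\lesssim c_\mu ,
\]
where $c_\mu=\sum_{\mu'}\min(\mu/\mu',\mu'/\mu)^{1/2}\|\tilde\Delta_{\mu'}(U_0-\bar U)\|_{H^s}$ is square summable. Hence $U^{(\mu)}-\bar U$ converges in $C([0,T];H^s)$, uniformly for data in $H^s$-compact subsets of \eqref{dataclass}. The limit solves \eqref{MHD} and inherits the bound in $L^2_tL^\infty_x$. Each map $U_0\mapsto U^{(\mu)}$ is continuous, by the $L^2$ difference bound and interpolation. So the solution map is continuous. Uniqueness follows from the $L^2$ difference bound. \qed

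\appendix
\section{Local stability for 2D ideal MHD}\label{app}

The estimate below involves the gradient of the approximate solution only.

\begin{lem}\label{stab}
Let $U$ solve \eqref{MHD}, with $U-\bar U\in L^\infty_tH^1_x$. Let $\tilde U$ be smooth, and let $\mathcal E=\pa_t\tilde U+A_k(\tilde U)\pa_k\tilde U$. Suppose that $U$ and $\tilde U$ take values in $\cO$. There is $C=C(\cO)$ such that, for all $\rho>0$,
\[
\|(U-\tilde U)(t)\|_{L^2(|x|\le\rho-Ct)}\le Ce^{Ct\|\nabla\tilde U\|_{L^\infty}}\Big(\|(U-\tilde U)(0)\|_{L^2(|x|\le\rho)}+\|\mathcal E\|_{L^1([0,t];L^2)}\Big).
\]
\end{lem}

\begin{proof}
Put $\mathbf d=(\varrho,\varrho S)$ and $\mathcal I(\mathbf d)=P/(\gamma-1)$. The function $\mathcal I$ is strictly convex and homogeneous of degree $\gamma$. We have
\[
\pa_t\mathbf d+\nabla\cdot(\mathbf d\,u)=0,\qquad\nabla P=\mathbf d\cdot\nabla\big(D\mathcal I(\mathbf d)\big).
\]
Let a prime denote the difference between a quantity for $U$ and the same quantity for $\tilde U$. Put
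\[
\mathbf y=D\mathcal I(\mathbf d)-D\mathcal I(\tilde{\mathbf d}),\qquad\mathcal J=\mathcal I(\mathbf d)-\mathcal I(\tilde{\mathbf d})-D\mathcal I(\tilde{\mathbf d})\cdot\mathbf d',\qquad\mathcal Z=|\nabla\tilde U||U'|+|\mathcal E| .
\]
Subtracting the equations and using $\nabla\cdot H=0$, we find
\begin{align*}
\varrho(\pa_t+u\cdot\nabla)u'&=-\mathbf d\cdot\nabla\mathbf y+(\operatorname{curl}H')\times H+O(\mathcal Z),\\
(\pa_t+\tilde u\cdot\nabla)H'&=\operatorname{curl}(u'\times H)+O(\mathcal Z),\\
(\pa_t+\tilde u\cdot\nabla)\mathcal J&=-\mathbf y\cdot\nabla\cdot(\mathbf d\,u')+O(\mathcal Z|U'|).
\end{align*}
These computations are valid for bounded functions in $H^1_{\rm loc}$. We multiply the first equation by $u'$ and the second by $H'$, and add all three. The explicit terms on the right combine into a divergence. So $\mathfrak e=\frac12\varrho|u'|^2+\frac12|H'|^2+\mathcal J$, which is comparable to $|U'|^2$, satisfies
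\[
\pa_t\mathfrak e+\nabla\cdot\mathbf q=O(\mathcal Z|U'|),\qquad|\mathbf q|\le C\mathfrak e .
\]
We integrate over the cone $\{|x|\le\rho-Ct\}$ and apply Gr\"onwall's inequality.
\end{proof}

\end{document}
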